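\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\tors}{tors}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Sd}{Sd}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\eps}{\varepsilon}

\title[Torsion homology in nonpositive curvature]{The sharp bound for torsion homology of analytic manifolds of nonpositive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed real analytic $n$-manifold with sectional curvature in $[-1,0]$ whose universal cover has no Euclidean factor. We show that the logarithm of the order of the torsion in $H_*(M;\Z)$ is at most $C(n)\vol(M)\log(2+1/\sys(M))$, where $\sys(M)$ is the length of a shortest closed geodesic. In every dimension $n\ge3$ this is attained, up to the constant, by manifolds of rank one. Bader, Gelander and Sauer asked whether their bound by the volume alone, valid in negative curvature for $n\neq3$, extends to nonpositive curvature. Our results show that it does not, even for analytic metrics of rank one, and they determine the optimal replacement for closed analytic manifolds.
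\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

The volume of a nonpositively curved manifold restricts its topology. By a theorem of Gromov, proved in \cite{BGS}, the Betti numbers of a closed $n$-manifold $M$ with sectional curvature $-1\le K<0$ are at most $C(n)\vol(M)$. For smooth metrics with $-1\le K\le0$ this is false. Gromov showed that it remains true if the metric is real analytic and the universal cover has no Euclidean de Rham factor. We call a closed connected Riemannian manifold \emph{admissible} if it is real analytic, satisfies $-1\le K\le 0$, and its universal cover has no Euclidean factor. After rescaling, all closed locally symmetric manifolds of noncompact type are admissible.

The torsion part of homology is harder to control. It has been studied intensively, in part because of its role in number theory \cite{BV}. Bader, Gelander and Sauer \cite{BaGeSa} proved that
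\begin{equation}\label{eq:linear}
\log|\tors H_k(M;\Z)|\le C(n)\vol(M)
\end{equation}
for closed manifolds with $-1\le K<0$ and $n\neq3$. In dimension three, Dehn filling gives counterexamples \cite{Gro}. In \cite[Section 1.5]{BaGeSa} they ask whether their results extend to nonpositive curvature, as Gromov's theorem does for analytic metrics. They single out manifolds of rank one as a case to be treated. They also explain why Gromov's proof gives no control of torsion: it is an induction over totally geodesic submanifolds, and these can have three-dimensional factors.

Two kinds of bounds are known in nonpositive curvature. For arithmetic locally symmetric manifolds, \eqref{eq:linear} follows from work of Gelander \cite{Gel} in the noncompact case and of Fr\k{a}czyk, Hurtado and Raimbault \cite{FHR} in general. Both use arithmeticity. Without it, the available bounds depend on the \emph{systole} $\sys(M)$, the length of a shortest closed geodesic. A cover by small balls gives $C(n)\vol(M)\max\{1,\sys(M)^{-n}\}$; see \cite{GV}, and see \cite{Sau} for related bounds for aspherical manifolds.

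We determine the correct bound for admissible manifolds. The systole cannot be removed in any dimension $n\geq 3$, but it enters only through its logarithm.

\subsection{The upper bound}

Our main result is the following.

\begin{theorem}\label{thm:upper}
For every $n$ there is $C=C(n)$ such that every admissible $n$-manifold $M$ satisfies, for all $k$,
\[
\log|\tors H_k(M;\Z)|\le C\vol(M)\,\log\Bigl(2+\frac1{\sys(M)}\Bigr).
\]
\end{theorem}

There is no restriction on the dimension or the rank, and three-dimensional factors are allowed. The proof also shows that $H_k(M;\Z)$ is generated by at most $C\vol(M)$ elements. It thus recovers Gromov's theorem for closed manifolds, without Morse theory. We do not treat noncompact manifolds of finite volume.

\subsection{Sharpness}

For $n\ge5$ one can violate \eqref{eq:linear} with products that have a hyperbolic $3$-manifold as a factor. The question in \cite{BaGeSa} is therefore mainly about manifolds with irreducible universal cover. The next theorem answers it.

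\begin{theorem}\label{thm:lower}
For every $n\ge3$ there is $C=C(n)$ with the following property. For all integers $j\ge1$ and $q\ge2$ there is an admissible $n$-manifold $M$ with
\[
\vol(M)\le Cj,\qquad \sys(M)\ge q^{-C},\qquad |\tors H_1(M;\Z)|\ge (q/C)^j .
\]
Its curvature is negative outside a finite union of tori of codimension two. In particular, $M$ has rank one and its universal cover is irreducible.
\end{theorem}

With $j=1$ we see that \eqref{eq:linear} fails for analytic manifolds of rank one in every dimension $n\ge4$. So does the finiteness of the number of homotopy types of bounded volume, and with it the counting theorem of \cite{BaGeSa}. Together, the two theorems give the order of the largest possible torsion in both parameters.

\begin{corollary}\label{cor:order}
Let $n\ge3$. Let $\mathcal T_n(v,s)$ be the supremum of $\log|\tors H_*(M;\Z)|$ over admissible $n$-manifolds with $\vol(M)\le v$ and $\sys(M)\ge s$. There is $C=C(n)$ such that for all $v\ge C$ and $0<s\le 1/C$,
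\[
C^{-1}\,v\log(1/s)\le \mathcal T_n(v,s)\le C\,v\log(1/s).
\]
\end{corollary}

\subsection{Outlines of proof}

To prove Theorem~\ref{thm:upper} we construct a chain map which induces the identity on homology, has rank at most $C\vol(M)$, and has norm polynomial in $1/\sys(M)$. Hadamard's inequality then bounds the torsion. We never estimate the torsion of a submanifold, so three-dimensional factors cause no difficulty.

There are three ingredients. The first is the set $E$ of points at which all short \emph{stable} deck transformations attain their minimal displacement. It contains the thick part and the cores of the thin part, and its image in $M$ is covered by $C\vol(M)$ balls of fixed radius. This is a version of Gromov's bound on the essential volume of singular submanifolds \cite{BGS}. The notion of stability and the induction in Proposition~\ref{prop:cover} are his.

The second is a chain map $\Theta$ of polynomial norm whose rank on each unit ball is bounded, however collapsed the ball is. It sends chains to a nerve whose simplices have Bieberbach groups as stabilizers, simplifies them over each simplex, and returns them to the manifold. Chain maps out of a nerve with simplexwise estimates are also used in \cite{BWY}, for filling inequalities.

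The third is a sequence of maps which push points towards the minimal sets of short deck transformations. Each step moves a simplex close to $E$, where $\Theta$ has small rank, or to a place where the relevant minimal set has smaller dimension. A minimal set can be very far away, and pushing all the way would make the norm too large. We therefore stop at a sparse family of distance levels, chosen so that few simplices lie near them.

The manifolds in Theorem~\ref{thm:lower} come from the cusp closing construction of Schroeder \cite{Sch}. See \cite{AS} for analytic metrics in constructions of this kind, and \cite{FM} for the simplicial volume of the resulting manifolds. What we add is a choice of slopes that produces much torsion, together with uniform estimates.

\subsection{Structure of the paper}

Section~\ref{sec:prelim} collects facts about isometries and chains. In Section~\ref{sec:cover} we cover the set $E$, and in Section~\ref{sec:compress} we construct $\Theta$. Theorem~\ref{thm:upper} is proved in Section~\ref{sec:upper}. Section~\ref{sec:lower} contains the proofs of Theorem~\ref{thm:lower} and Corollary~\ref{cor:order}.

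\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

The letter $C$ denotes a constant that depends only on $n$ and may change from line to line. Until the end of Section~\ref{sec:upper}, $M=X/\Gamma$ is an admissible $n$-manifold with universal cover $X$, and
\[
s=\min\{1,\sys(M)\}.
\]
Balls are closed. By volume comparison, a ball of radius $2$ in $X$ contains at most $Cr^{-n}$ points at mutual distance at least $r$, for $0<r\le1$.

For a nonempty closed convex set $Y\subset X$, the nearest point projection $\pi_Y$ is $1$-Lipschitz. The displacement function $d_\gamma(x)=d(x,\gamma x)$ of $\gamma\in\Gamma$ is convex and $2$-Lipschitz, and $d_\gamma\ge s$ if $\gamma\ne1$. If $\gamma Y=Y$, then
\begin{equation}\label{eq:proj}
d_\gamma(\pi_Y(x))\le d_\gamma(x)\qquad\text{for all }x\in X.
\end{equation}

\subsection{Minimal sets and stable elements}

Let $\Min(\gamma)$ be the set where $d_\gamma$ attains its infimum. It is nonempty since $M$ is closed, and $\Min(\gamma)\subset\Min(\gamma^i)$ for all $i$. For $S\subset\Gamma$ put $\Min(S)=\bigcap_{\gamma\in S}\Min(\gamma)$, with $\Min(\varnothing)=X$. Let $\Gamma_u(x)$ be the group generated by all $\gamma\in\Gamma$ with $d_\gamma(x)\le u$. We use three standard facts; see \cite{BGS} and \cite[Chapters II.6, II.7]{BH}.

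\begin{enumerate}
\item[(F1)] If the elements of $S$ commute, then $\Min(S)$ is nonempty and equals $\Min(\langle S\rangle)$. It is preserved by every element that commutes with $S$.
\item[(F2)] Each nonempty set $\Min(S)$ is a complete connected totally geodesic submanifold. Hence two nested sets of this form with the same dimension are equal. Moreover, $\Min(\gamma)\ne X$ for $\gamma\neq1$.
\item[(F3)] There are $\eps=\eps(n)\in(0,1]$ and $m=m(n)$ such that for $u\le\eps$ the group $\Gamma_u(x)$ preserves a flat $F\subset X$ and acts cocompactly on it. The elements acting on $F$ by translations form a normal free abelian subgroup of rank $\dim F$ and index at most $m$, the \emph{translation subgroup}.
\end{enumerate}

Fact (F3) combines the Margulis lemma, the solvable subgroup and flat torus theorems, and Bieberbach's theorem. Analyticity and the absence of a Euclidean factor enter only through (F2). Indeed, $d_\gamma^2$ is analytic, so $\Min(\gamma)$ contains the whole geodesic through any two of its points, and a nontrivial isometry of constant displacement splits off a Euclidean factor.

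Put $N=m!$. An element $\beta\neq1$ is \emph{stable} if $\Min(\beta^N)=\Min(\beta)$. For $\gamma\ne1$ the sets $\Min(\gamma^{N^i})$ increase with $i$, so (F2) shows that
\begin{equation}\label{eq:power}
\gamma^{N^i}\text{ is stable for some }0\le i\le n .
\end{equation}
For $x\in X$ and $0<t\le\eps$ define
\[
S_t(x)=\{\beta\in\Gamma:\ \beta\text{ is stable and }d_\beta(x)\le t\},\qquad W_t(x)=\Min(S_t(x)).
\]

\begin{lemma}\label{lem:stable}
The set $S_\eps(x)$ lies in the translation subgroup of $\Gamma_\eps(x)$, so its elements commute. For $t\le\eps$, the submanifold $W_t(x)$ has positive dimension and is preserved by $S_\eps(x)$.
\end{lemma}

\begin{proof}
Let $F$ be the flat from (F3) and let $\beta\in S_\eps(x)$. Then $\beta^N$ translates $F$, so $F\subset\Min(\beta^N)=\Min(\beta)$ by \eqref{eq:proj}. Thus $\beta$ has constant displacement on $F$ and acts on it by a translation. By (F1), $W_t(x)$ is nonempty and invariant. It is not a point, because $\Gamma$ acts freely.
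\end{proof}

\subsection{Chains}

For a set $Y$ let $B_q(Y)$ be the free abelian group on $Y^{q+1}$, with the usual boundary operator. We call the tuples \emph{simplices} and write $\|\cdot\|$ for the $\ell^1$-norm. The cone $y*b$ is obtained by prefixing $y$ to every simplex of the chain $b$. A map of sets induces a chain map, which we denote by the same letter. All our chain maps send vertices to vertices.

Since $\Gamma$ acts freely on $X$, the complex $B(X)$ is a free $\Z\Gamma$-resolution of $\Z$. We denote coinvariants by a bar. Thus $\overline{B(X)}$ is free abelian on the orbits of simplices, and its homology is $H_*(M;\Z)$.

The next lemma is a quantitative form of the theorem on small simplices \cite[Proposition 2.21]{Hat}. We write $\conv\sigma$ for the closed convex hull of the vertices of $\sigma$.

\begin{lemma}\label{lem:sd}
Let $Y$ be a Hadamard manifold and $\rho>0$. There is a chain map $\Sd_\rho\colon B(Y)\to B(Y)$, commuting with all isometries, with the following property. For each $q$-simplex $\sigma$, the simplices of $\Sd_\rho\sigma$ lie in $\conv\sigma$ and have diameter at most $\rho$, and
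\[
\|\Sd_\rho\sigma\|\le(2+\diam(\sigma)/\rho)^{C(q)}.
\]
\end{lemma}

\begin{proof}
For $\sigma=(y_0,\dots,y_q)$ let $b_\sigma\in\conv\sigma$ minimize $\sum_i d(\cdot,y_i)^2$. Jensen's inequality \cite{Stu} gives $d(b_\sigma,y_i)\le\frac q{q+1}\diam\sigma$. Balls are convex, so the same bound holds for the distance from $b_\sigma$ to any point of $\conv\sigma$. Set $\mathsf s=\mathrm{id}$ and $\mathsf t=0$ in degree zero, and inductively
\[
\mathsf s\sigma=b_\sigma*\mathsf s\partial\sigma,\qquad \mathsf t\sigma=b_\sigma*(\sigma-\mathsf t\partial\sigma).
\]
Then $\mathsf s$ is a chain map and $\partial\mathsf t+\mathsf t\partial=\mathrm{id}-\mathsf s$. Both $\mathsf s\sigma$ and $\mathsf t\sigma$ lie in $\conv\sigma$ and have norm at most $C(q)$. The simplices of $\mathsf s\sigma$ have diameter at most $\frac q{q+1}\diam\sigma$.

Let $j(\sigma)\ge0$ be the least integer $j$ with $(\frac q{q+1})^j\diam\sigma\le\rho$. It does not increase on passing to a face. Put $\mathsf D\sigma=\sum_{i<j(\sigma)}\mathsf t\mathsf s^i\sigma$ and $\Sd_\rho=\mathrm{id}-\partial\mathsf D-\mathsf D\partial$. Then
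\[
\Sd_\rho\sigma=\mathsf s^{j(\sigma)}\sigma+\sum_{\sigma'}\pm\sum_{j(\sigma')\le i<j(\sigma)}\mathsf t\mathsf s^i\sigma',
\]
where $\sigma'$ runs over the faces of codimension one. All assertions follow from this formula.
\end{proof}

We also need a lemma of Gabber; see \cite{Sou}.

\begin{lemma}\label{lem:gabber}
Let $U\subset\Z^l$ be a subgroup of rank $r$ generated by vectors of $\ell^1$-norm at most $L$. Then $|\tors(\Z^l/U)|\le L^r$.
\end{lemma}

\begin{proof}
Choose $r$ independent generators and let $U'$ be their span. Then $\tors(\Z^l/U)$ is a quotient of $\tors(\Z^l/U')$. The order of the latter divides every $r\times r$ minor of the matrix of chosen generators. Now apply Hadamard's inequality to a nonzero minor.
\end{proof}

\section{Points of minimal displacement}\label{sec:cover}

Put $\tau=\eps/4$ and
\[
E=\{x\in X:\ x\in W_\tau(x)\}.
\]
In this section we prove that $E$ is small in the following sense.

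\begin{proposition}\label{prop:cover}
The set $E$ is covered by the $\Gamma$-translates of at most $C\vol(M)$ balls of radius $\tau$.
\end{proposition}

\begin{lemma}\label{lem:few}
For $x\in E$, the set $\{\pi_{\Min(S)}(x): S\subset S_\eps(x)\}$ has at most $C$ elements.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the translation subgroup of $\Gamma_\eps(x)$. By (F1), the set $\Lambda_0=\{\lambda\in\Lambda:x\in\Min(\lambda)\}$ is a subgroup. Let $S\subset S_\eps(x)$. The set $\Min(S)$ is $\Lambda$-invariant, so \eqref{eq:proj} shows that $\pi_{\Min(S)}(x)\in\Min(\Lambda_0)$. This point is therefore also the projection of $x$ to
\[
\Min(S)\cap\Min(\Lambda_0)=\Min(\langle S,\Lambda_0\rangle),
\]
and it depends only on the image of $S$ in $\Lambda/\Lambda_0$. It remains to show that the image of $S_\eps(x)$ has at most $C$ elements.

Suppose that $1\neq\lambda\in\Lambda$ and $d_\lambda(x)\le\tau N^{-n}$. By \eqref{eq:power}, some $\lambda^{N^i}$ with $i\le n$ lies in $S_\tau(x)$. As $x\in E$, we have $S_\tau(x)\subset\Lambda_0$, so $\lambda^{N^n}\in\Lambda_0$. The abelian group $\Lambda/\Lambda_0$ is generated by $n$ elements, so such $\lambda$ represent at most $N^{n^2}$ classes, counting the trivial one. Now cover $B(x,\eps)$ by $C$ sets of diameter at most $\tau N^{-n}$. If $\beta,\beta'\in S_\eps(x)$ send $x$ into the same set, then $d_{\beta^{-1}\beta'}(x)\le\tau N^{-n}$. Hence $S_\eps(x)$ represents at most $CN^{n^2}$ classes.
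\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cover}]
Let $E^d=\{x\in E:\dim W_\tau(x)\ge d\}$. We prove the assertion for $E^d$ by downward induction on $d$. At the cost of a factor $C$ in their number, the balls can always be taken to have centres in $E$.

If $x\in E^n$, then $S_\tau(x)=\varnothing$ by (F2). By \eqref{eq:power}, $d_\gamma(x)>\tau N^{-n}$ for all $\gamma\neq1$. So the injectivity radius is at least $1/C$ on the image of $E^n$ in $M$, and a maximal $\tau$-separated subset of this image has at most $C\vol(M)$ points.

Now let $y\in E$ be such that $Y=W_\tau(y)$ has dimension $d<n$. Among the sets $\Min(S)$ with $S\subset S_\tau(y)$ that properly contain $Y$, choose a minimal one, $Y'=\Min(S)$. There is such a set, since $S$ may be empty. Let $c$ be a geodesic ray in $Y'$ which starts at $y$ and is perpendicular to $Y$. The finite set
\[
S'=\{\beta\in S_\tau(y):Y'\not\subset\Min(\beta)\}
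\]
is nonempty. For $\beta\in S'$ we have $Y'\cap\Min(\beta)=Y$ by minimality. Hence the convex function $d_\beta\circ c$ has a strict minimum at $0$ and tends to infinity. So there is a point $x$ on $c$ with $\min_{\beta\in S'}d_\beta(x)=2\tau$. Let $\beta\in S'$ attain this minimum. The elements of $S$ have constant displacement on $Y'$, so
\begin{equation}\label{eq:visible}
Y=\Min(S\cup\{\beta\}),\qquad S\cup\{\beta\}\subset S_{2\tau}(x),\qquad y=\pi_Y(x).
\end{equation}

We claim that $x\in E^{d+1}$. Let $\gamma\in S_\tau(x)$. By Lemma~\ref{lem:stable} and \eqref{eq:visible}, $\gamma$ preserves $Y$, so $\gamma\in S_\tau(y)$ by \eqref{eq:proj}. Since $d_\gamma(x)<2\tau$, we have $\gamma\notin S'$, that is, $Y'\subset\Min(\gamma)$. Thus $x\in Y'\subset W_\tau(x)$, which proves the claim.

By induction, $x$ is within distance $\tau$ of a point $x_0\in E$ from a fixed family of at most $C\vol(M)$ orbits. Then $S\cup\{\beta\}\subset S_{4\tau}(x_0)=S_\eps(x_0)$ and $d(y,\pi_Y(x_0))\le\tau$. By Lemma~\ref{lem:few}, the points $\pi_Y(x_0)$ that arise in this way lie in at most $C\vol(M)$ orbits. This completes the induction.
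\end{proof}

\section{A chain map of locally bounded rank}\label{sec:compress}

Fix the constants
\[
\delta=\frac{\eps}{16n},\qquad\rho=\frac{\delta}{20m(n+2)}.
\]
Let $P\subset X$ be the preimage of a maximal $\rho$-separated subset of $M$. Distinct points of $P$ are at distance at least $\min\{\rho,s\}$, and points in distinct orbits are at distance at least $\rho$. Hence a ball of radius $2$ contains at most $Cs^{-n}$ points of $P$ and meets at most $C$ orbits of $P$. Also $|P/\Gamma|\le Cs^{-n}\vol(M)$.

Let $A\subset B(X)$ be the subcomplex spanned by the simplices of dimension at most $n$ and diameter at most $3\rho$ with vertices in $P$. Then
\begin{equation}\label{eq:sizeA}
\operatorname{rank}\bar A\le(2/s)^{C}\vol(M).
\end{equation}
Choose an equivariant map $\nu\colon X\to P$ that moves points by at most $\rho$. We obtain an equivariant chain map
\[
R=\nu\circ\Sd_\rho\colon B_{\le n}(X)\to A .
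\]
The vertices of $R\sigma$ are within distance $\rho$ of $\conv\sigma$, and $\|R\sigma\|\le(2+\diam\sigma)^C$.

\begin{proposition}\label{prop:theta}
There is an equivariant chain map $\Theta\colon A\to A$ with the following properties.
\begin{enumerate}
\item $\|\Theta\sigma\|\le(2/s)^C$ for every simplex $\sigma$.
\item For every $x\in X$, the chains $\Theta\sigma$, where $\sigma$ has its first vertex in $B(x,1)$, span a subgroup of rank at most $C$ in $\bar A$.
\item If $\sigma$ has first vertex $x$ and $\beta\in S_\eps(x)$, then $d_\beta\le d_\beta(x)+\delta$ at every vertex of $\Theta\sigma$.
\end{enumerate}
\end{proposition}

We first treat a single group $\Gamma_u(p)$. We use two facts from Minkowski's reduction theory \cite[Chapter 12]{Cas}. The lengths of the vectors of a reduced basis of a lattice of rank $r$ are at most $C(r)$ times the successive minima. Moreover, only finitely many matrices in $\mathrm{GL}_r(\Z)$ transform some reduced positive definite form into a reduced form.

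\begin{lemma}\label{lem:local}
Let $p\in X$, $u\le\eps$ and $H=\Gamma_u(p)$. There are an $H$-equivariant chain map $c\colon B(X)\to B(X)$ and an $H$-equivariant homotopy $h$ with $\partial h+h\partial=\mathrm{id}-c$, such that the following holds for simplices $b$ of dimension at most $n$.
\begin{enumerate}
\item The simplices that occur in the chains $cb$ have their vertices in $Hp$ and belong to at most $C$ orbits of $H$.
\item Every vertex of $hb$ lies in $Hp$ or is a vertex of $b$.
\item If $b$ lies in $B(p,D)$ with $D\ge1$, then $cb$ and $hb$ have norm at most $(2D/s)^C$ and lie in $B(p,(2D/s)^C)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F$ be the flat and $\Lambda$ the translation subgroup from (F3). Put $r=\dim F$ and $o=\pi_F(p)$. The defining generators of $H$ move $p$, and hence $o$, by at most $1$. The subgroup $\Lambda$ is generated by words of length at most $2m$ in them, and these are translations of length at most $2m$. Nontrivial translations have length at least $s$, so $\Lambda$ has covolume at least $s^r/C$.

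We first show that
\begin{equation}\label{eq:orbit}
d(p,\gamma p)\le(2/s)^C\bigl(1+d(o,\gamma o)\bigr)\qquad\text{for all }\gamma\in H.
\end{equation}
Choose $r$ linearly independent translations $v_1,\dots,v_r$ among the above generators of $\Lambda$. They span a subgroup $\Lambda'$ of index $I\le Cs^{-r}$ in $H$. Write $\gamma=\lambda\gamma'$, where $\lambda\in\Lambda'$ and $\gamma'$ is a word of length at most $I$. The translation $\lambda$ has length at most $I+d(o,\gamma o)$. By Cramer's rule, its coordinates in the basis $v_1,\dots,v_r$ are at most $Cs^{-r}(I+d(o,\gamma o))$ in absolute value. This bounds the word length of $\gamma$ and proves \eqref{eq:orbit}.

Next choose a reduced basis of $\Lambda$. Its vectors have length at most $C$, and its determinant is at least $s^r/C$ in absolute value. The linear parts of the elements of $H$ preserve the corresponding reduced form, so their matrices have entries bounded by $C$. Take the inner product for which this basis is orthonormal and average it over the linear parts. This gives an $H$-invariant Euclidean metric $d'$ on $F$ with
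\[
d/C\le d'\le(2/s)^C d,
\]
for which the basis defines a $C$-bilipschitz map $\R^r\to(F,d')$. In particular, the orbit $Ho$ is $C$-dense for $d'$, and a $d'$-ball of radius $D\ge1$ contains at most $CD^r$ of its points.

Since $H$ acts freely on $F$, there is an equivariant map $\kappa\colon F\to Hp$ such that $\kappa(y)=\gamma p$ implies $d'(y,\gamma o)\le C$. Define
\[
c=\kappa\circ\Sd_1\circ\pi_F,
\]
where $\Sd_1$ refers to $(F,d')$. The simplices of $cb$ have the form $(\gamma_0p,\dots,\gamma_qp)$ with $d'(\gamma_0o,\gamma_io)\le C$. This gives (1). The bounds on $cb$ in (3) follow from Lemma~\ref{lem:sd} and \eqref{eq:orbit}.

Finally, define $hb=b_0*(b-cb-h\partial b)$ inductively, where $b_0$ is the first vertex of $b$. Then $h$ is equivariant and $\partial h+h\partial=\mathrm{id}-c$. The remaining assertions follow by induction on the dimension.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:theta}]
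\emph{Step 1: the nerve.} For $0\le q\le n$ put $u_q=6\rho(n+1-q)$. For a simplex $\sigma=(p_0,\dots,p_q)$ of $A$ define
\[
H_\sigma=\Gamma_{u_q}(p_0),\qquad[\sigma]=(H_\sigma p_0,\dots,H_\sigma p_q).
\]
Let $Z_q$ be the set of these tuples of orbits. The group $\Gamma$ acts on $Z_q$, and the stabilizer of $z=[\sigma]$ is $H_\sigma$, which we also denote by $H_z$.

We check that $[\sigma]$ determines $[\sigma']$ for each face $\sigma'$ of codimension one. We have $H_\sigma\subset H_{\sigma'}$, because $u_{q-1}=u_q+6\rho$. Another representative of $[\sigma]$ arises by moving each vertex by an element of $H_\sigma$. This conjugates $H_{\sigma'}$ by one of its own elements, and so it changes neither $H_{\sigma'}$ nor $[\sigma']$. Therefore the free abelian groups on $Z_0,\dots,Z_n$ form a chain complex $C(Z)$, and $\sigma\mapsto[\sigma]$ is an equivariant chain map.

The $\Gamma$-orbit of $[\sigma]$ is determined by the $\Gamma$-orbits of the vertices of $\sigma$. Indeed, if $(p_0,\gamma_1p_1,\dots,\gamma_qp_q)$ is also a simplex of $A$, then $d_{\gamma_i}(p_0)\le6\rho\le u_q$, so $\gamma_i\in H_\sigma$. Consequently,
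\begin{equation}\label{eq:nerve}
\text{the classes $[\sigma]$ with $\sigma$ in a given ball of radius $2$ lie in at most $C$ orbits.}
\end{equation}

\emph{Step 2: the map.} For one $z=[(p_0,\dots,p_q)]$ in each orbit, let $c_z,h_z$ be given by Lemma~\ref{lem:local} with $p=p_0$ and $u=u_q$. Define them for all other $z$ by $c_{\gamma z}=\gamma c_z\gamma^{-1}$ and $h_{\gamma z}=\gamma h_z\gamma^{-1}$. This is consistent because $c_z$ and $h_z$ are $H_z$-equivariant. For the same reason, the conclusions of the lemma hold with $p$ equal to the first vertex of any representative of $z$.

Consider $C(Z)\otimes B(X)$ with the diagonal action and the differential $\partial'+\partial''$. For $z\in Z_q$ we have $\partial'(z\otimes b)=\partial z\otimes b$ and $\partial''(z\otimes b)=(-1)^qz\otimes\partial b$. Define equivariant operators by
\[
c(z\otimes b)=z\otimes c_zb,\qquad h(z\otimes b)=(-1)^qz\otimes h_zb .
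\]
Then $\partial''h+h\partial''=\mathrm{id}-c$. The chain map
\[
\Psi=\mathrm{id}-(\partial'+\partial'')h-h(\partial'+\partial'')
\]
therefore equals $c+\omega$, where $\omega=-(\partial'h+h\partial')$. The operator $\omega$ lowers the degree in the first factor by one, so $\omega^{n+1}=0$. Telescoping gives
\begin{equation}\label{eq:telescope}
\Psi^{n+1}=\sum_{i=0}^n\Psi^i\,c\,\omega^{n-i}.
\end{equation}
Let $\Delta\colon A\to C(Z)\otimes B(X)$ be the Alexander--Whitney map
\[
\Delta(p_0,\dots,p_q)=\sum_{i=0}^q[(p_0,\dots,p_i)]\otimes(p_i,\dots,p_q).
\]
Let $e\colon C(Z)\otimes B(X)\to B(X)$ send $z\otimes b$ to $b$ if $z\in Z_0$, and to $0$ otherwise. Both are equivariant chain maps. We set
\[
\Theta=R\,e\,\Psi^{n+1}\Delta .
\]

\emph{Step 3: the estimates.} Let $\sigma$ be a simplex of $A$ with first vertex $x$. Every class $z$ that occurs in the computation of $\Psi^{n+1}\Delta\sigma$ is the class of a face of $\sigma$, possibly $\sigma$ itself. Applying Lemma~\ref{lem:local}(3) a bounded number of times, we see that $e\Psi^{n+1}\Delta\sigma$ has norm at most $(2/s)^C$ and lies in $B(x,(2/s)^C)$. This proves (1).

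Suppose that $x$ ranges over a ball of radius $1$. By \eqref{eq:nerve} and Lemma~\ref{lem:local}(1), the chains $c\,\omega^{n-i}\Delta\sigma$ are combinations of generators $z\otimes b$ from at most $C$ orbits of $\Gamma$. The maps $Re\Psi^i$ are linear and equivariant, so (2) follows from \eqref{eq:telescope}.

For (3), put $u=6\rho(n+2)$ and $H=\Gamma_u(x)$. This group contains $H_{\sigma'}$ for every face $\sigma'$ of $\sigma$. So every vertex of $e\Psi^{n+1}\Delta\sigma$ has the form $\gamma y$, where $\gamma\in H$ and $y$ is a vertex of $\sigma$. Let $\Lambda$ be the translation subgroup of $\Gamma_\eps(x)$. Since $H\cap\Lambda$ has index at most $m$ in $H$, we can write $\gamma=\lambda\gamma'$ with $\lambda\in\Lambda$ and $d_{\gamma'}(x)\le mu$. By Lemma~\ref{lem:stable}, $\beta$ commutes with $\lambda$, and therefore
\[
d_\beta(\gamma y)=d_\beta(\gamma'y)\le d_\beta(x)+2mu+6\rho .
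\]
By convexity of $d_\beta$, applying $R$ increases this bound by at most $2\rho$. Finally, $2mu+8\rho\le\delta$.
\end{proof}

\section{Proof of Theorem~\ref{thm:upper}}\label{sec:upper}

For $0\le d\le n$ put $t_d=\tau+4\delta(n-d)$, so that $\tau\le t_d\le\eps/2$. Let $A[d]\subset A$ be the subgroup spanned by the simplices whose first vertex $x$ satisfies $\dim W_{t_d}(x)\le d$. It is $\Gamma$-invariant, but need not be a subcomplex. We have $A[n]=A$, and $A[0]=0$ by Lemma~\ref{lem:stable}. The theorem will follow by applying the next proposition $n$ times.

\begin{proposition}\label{prop:step}
For $1\le d\le n$ there are an equivariant chain map $\Phi_d\colon A\to A$ and a subgroup $V_d\subset\bar A$ of rank at most $C\vol(M)$ such that $\|\Phi_d\sigma\|\le(2/s)^C$ for all simplices $\sigma$ and
\[
\bar\Phi_d\bigl(\bar A[d]\bigr)\subset\bar A[d-1]+V_d .
\]
\end{proposition}

\begin{proof}
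Write $t=t_d$. For $p\in P$ put
\[
Y(p)=W_{t+\delta}(p),\qquad r(p)=d(p,Y(p)).
\]
Call $p$ \emph{active} if $\dim Y(p)=d$. Given $L\ge2$ and $\theta\in[0,L)$, call a simplex of $A$ \emph{marked} if its first vertex $p$ has $r(p)$ within distance $1$ of $\theta+L\Z$. For uniformly distributed $\theta$, a given simplex is marked with probability at most $2/L$. By \eqref{eq:sizeA} we can thus fix $L\le(2/s)^C$ and $\theta$ so that there are at most $\vol(M)$ orbits of marked simplices.

Call the numbers $0,\theta,\theta+L,\theta+2L,\dots$ \emph{levels}. Define an equivariant map $f\colon P\to X$ as follows. If $p$ is not active, then $f(p)=p$. If $p$ is active, then $f(p)$ is the point on the segment from $p$ to $\pi_{Y(p)}(p)$ whose distance from $Y(p)$ is the largest level not exceeding $r(p)$. Put
\[
\Phi_d=\Theta\,R\,f .
\]
Since $f$ moves points by at most $L$, the norm bound holds. Let $V_d$ be spanned by the images in $\bar A$ of the following chains:
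\begin{itemize}
\item $\Phi_d\sigma$ and $\Theta\sigma$, for all marked $\sigma$;
\item $\Theta\sigma$, for all $\sigma$ whose first vertex is within distance $4\rho$ of a point of $E$.
\end{itemize}
By Propositions~\ref{prop:cover} and~\ref{prop:theta}(2), the rank of $V_d$ is at most $C\vol(M)$.

Let $\sigma\in A[d]$ be an unmarked simplex with first vertex $x$, and let $\sigma'$ be a simplex of $Rf\sigma$ with first vertex $x'$. It suffices to show that the image of $\Theta\sigma'$ in $\bar A$ lies in $\bar A[d-1]$ or in $V_d$.

Put $Y=W_t(x)$, so that $\dim Y\le d$. Every vertex $y$ of $\sigma$ satisfies $S_t(x)\subset S_{t+\delta}(y)\subset S_{t+2\delta}(x)$, and hence
\begin{equation}\label{eq:nest1}
W_{t+2\delta}(x)\subset Y(y)\subset Y .
\end{equation}
If $y$ is active, then $Y(y)=Y$ by (F2). So in all cases $f(y)$ lies on the segment from $y$ to $\pi_Y(y)$. Each $\beta\in S_\eps(x)$ preserves $Y$. By \eqref{eq:proj} and convexity, $d_\beta(f(y))\le d_\beta(y)\le d_\beta(x)+6\rho$. As $x'$ is within distance $\rho$ of $\conv(f\sigma)$, we get $d_\beta(x')\le d_\beta(x)+\delta$. Therefore
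\begin{equation}\label{eq:nest2}
W_{t+3\delta}(x')\subset W_{t+2\delta}(x),\qquad W_{t+3\delta}(x')\subset Y(x')\subset Y .
\end{equation}

Suppose first that $\dim W_{t+3\delta}(x')<d$. By Proposition~\ref{prop:theta}(3), every vertex $x''$ of $\Theta\sigma'$ satisfies $S_{t+3\delta}(x')\subset S_{t+4\delta}(x'')$. Since $t+4\delta=t_{d-1}$, it follows that $\Theta\sigma'\in A[d-1]$.

Now suppose that $\dim W_{t+3\delta}(x')\ge d$. By (F2), all sets in \eqref{eq:nest1} and \eqref{eq:nest2} are then equal to $Y$ and have dimension $d$. Thus all vertices $y$ of $\sigma$ are active, and $|r(y)-r(x)|\le3\rho$. Because $\sigma$ is not marked, they are all moved to the same level $r_0$. On these vertices $f$ is therefore the nearest point projection to the convex set $\{d(\cdot,Y)\le r_0\}$. So $f\sigma$ lies in $B(f(x),3\rho)$, and
\[
d(x',f(x))\le4\rho .
\]
If $r_0>0$, then $r_0\in\theta+L\Z$ and $|r(x')-r_0|\le4\rho$, so $\sigma'$ is marked. If $r_0=0$, then $f(x)\in Y$. Moreover $S_\tau(f(x))\subset S_{t+3\delta}(x')$, so $Y\subset W_\tau(f(x))$, and hence $f(x)\in E$. In both cases the image of $\Theta\sigma'$ lies in $V_d$.
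\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
The groups $H_k(M;\Z)$ with $k\ge n$ are torsion free, so let $k<n$. Put $\Phi=\Phi_1\circ\dots\circ\Phi_n$, and let $D=\bar\Phi(\bar A)$, a subcomplex of $\bar A$. Since $A[n]=A$ and $A[0]=0$, Proposition~\ref{prop:step} gives
\[
D\subset V_1+\bar\Phi_1(V_2)+\dots+\bar\Phi_1\cdots\bar\Phi_{n-1}(V_n).
\]
So $D$ has rank at most $C\vol(M)$. It is generated by the images of the simplices of $A$, and these have norm at most $(2/s)^C$.

The map $\Phi R\colon B_{\le n}(X)\to B(X)$ is an equivariant chain map that preserves the augmentation. By the comparison theorem for free resolutions, it induces the identity on $H_k(\overline{B(X)})=H_k(M;\Z)$. On coinvariants it factors through $D$. Hence $H_k(M;\Z)$ is a direct summand of $H_k(D)$, and in particular it is generated by at most $C\vol(M)$ elements. The group $H_k(D)$ is a subgroup of $\bar A_k/\partial D_{k+1}$. Lemma~\ref{lem:gabber}, applied to $\partial D_{k+1}$, now yields
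\[
\log|\tors H_k(M;\Z)|\le C\vol(M)\log(2/s).
\]
Since $\log(2/s)\le2\log(2+1/\sys(M))$, the theorem follows.
\end{proof}

\section{Manifolds with large torsion}\label{sec:lower}

Throughout this section $n\ge3$. We describe the metrics first and then choose the hyperbolic manifold and the slopes.

\subsection{Analytic cusp closing}

Let $Q$ be a compact manifold obtained from a hyperbolic $n$-manifold of finite volume by removing disjoint horoball neighbourhoods of the cusps. Assume that all boundary components are flat tori. A \emph{slope} on such a torus $T=\R^{n-1}/\Lambda$ is a primitive vector $\alpha\in\Lambda=H_1(T;\Z)$.

We have $\R^{n-1}/\Z\alpha=S^1\times\alpha^\perp$, and $\Lambda/\Z\alpha$ acts by rotations on the first factor and by a lattice of translations on the second. So $T$ bounds the manifold $(D^2\times\alpha^\perp)/(\Lambda/\Z\alpha)$, whose \emph{core} is the image of $\{0\}\times\alpha^\perp$. Given one slope on each boundary torus, attaching these pieces produces a closed analytic manifold $M$, the \emph{filling} of $Q$. By van Kampen's theorem, $H_1(M;\Z)$ is the quotient of $H_1(Q;\Z)$ by the slopes.

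\begin{lemma}\label{lem:fill}
There is $\ell_0>0$ with the following property. If all slopes have length in $[\ell_0,\ell]$, then $M$ has an analytic metric with $-1\le K\le0$, with $K<0$ outside the cores, and with
\[
\vol(M)\le C_Q,\qquad\sys(M)\ge\ell^{-C_Q}.
\]
Here $C_Q$ depends only on $Q$.
\end{lemma}

\begin{proof}
Let $\chi\colon\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For a large constant $R_0$ put
\[
f(r)=\tfrac12\bigl(e^r-\chi(r-R_0)e^{-r}\bigr),\qquad h(r)=\tfrac12\bigl(e^r+\chi(r-R_0)e^{-r}\bigr),
\]
and let $\ell_0=\pi e^{R_0+2}$. For a slope $\alpha$ define $R_\alpha$ by $|\alpha|=\pi e^{R_\alpha}$. On the attached piece use polar coordinates $(r,\vartheta)$ on the disc, with $r\le R_\alpha$, and the metric
\[
dr^2+f(r)^2d\vartheta^2+\frac{h(r)^2}{h(R_\alpha)^2}\,g_{\alpha^\perp}.
\]
For $r\ge R_0+1$ this is the cusp metric $dr^2+e^{2(r-R_\alpha)}g_T$, so we obtain a smooth metric $g$ on $M$. Near the union $Z$ of the cores we have $f=\sinh$ and $h=\cosh$, so $g$ is analytic there.

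On the attached pieces the curvature operator is diagonal, with eigenvalues among
\[
-f''/f,\qquad-h''/h,\qquad-f'h'/(fh),\qquad-(h'/h)^2 .
\]
If $R_0$ is large, these lie between $-2$ and $-\frac12\tanh^2r$. Hence $-2\le K_g\le-a\,d(\cdot,Z)^2$ on $M$ for some $a>0$. Each attached piece has volume at most $C\vol(T)$, and its points are within distance $R_\alpha$ of $T$.

We now make the metric analytic. Cartan's Theorems A and B hold on real analytic manifolds: coherent analytic sheaves are generated by global sections and have no higher cohomology. Moreover, smooth tensor fields on a closed analytic manifold are $C^2$-limits of analytic ones. See \cite{Car,Gra}. By Theorem A there are finitely many analytic functions $u_i$ on $M$ with common zero set $Z$. Put $u=(\sum u_i^2)^2$, and let $\mathcal S$ be the sheaf of analytic symmetric $2$-tensors. The sheaf $\mathc al{S}/u\mathcal S$ is supported on $Z$, so $g$ defines a global section of it. By Theorem B this section lifts to an analytic tensor $g_0$ on $M$. Thus $g=g_0+uk$ with $k$ smooth.

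Let $k'$ be analytic and $\eta$-close to $k$ in $C^2$, and put $g'=g_0+uk'$. The function $u$ vanishes to order at least four along $Z$. So the $2$-jet of $g'-g$, and with it the difference of the sectional curvatures, is $O(\eta\,d(\cdot,Z)^2)$. For small $\eta$, depending on $M$, the analytic metric $g'$ is therefore $2$-bilipschitz to $g$ and satisfies $-4\le K_{g'}\le-\frac a2d(\cdot,Z)^2$. We use the metric $4g'$. Then
\[
1/C_Q\le\vol(M)\le C_Q,\qquad\diam(M)\le C_Q\log\ell .
\]

Suppose that $x\in M$ lies on a closed geodesic of length $l\le1$. A ball of radius $2$ in the universal cover then covers $B(x,1)$ at least $1/l$ times, so $\vol B(x,1)\le Cl$. The Bishop--Gromov inequality gives $\vol(M)\le Cl\,e^{(n-1)\diam(M)}$. This proves the bound on the systole.
\end{proof}

\subsection{A cusped hyperbolic manifold}

We use congruence subgroups and totally geodesic hypersurfaces, as in the work of Millson \cite{Mil}. A properly embedded compact co-oriented hypersurface in $Q$ has a \emph{dual class} $H_1(Q;\Z)\to\Z$, given by the intersection number.

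\begin{lemma}\label{lem:arith}
There is a manifold $Q$ as above, all of whose slopes have length at least $\ell_0$, with disjoint properly embedded co-oriented hypersurfaces $\Sigma,\Sigma'$ and dual classes $\varphi,\psi$, such that the following holds.
\begin{enumerate}
\item No boundary torus meets both $\Sigma$ and $\Sigma'$. The class $\varphi$ is nonzero on every boundary torus that meets $\Sigma$, and $\psi\neq0$.
\item There is a map $(S,\partial S)\to(\Sigma,\partial\Sigma)$ from a compact oriented surface with nonempty boundary. For every boundary torus $T$ that it meets, the curves of $\partial S$ mapped to $T$ represent positive multiples of a single slope $a_T$, and $\varphi(a_T)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use the hyperboloid model $\HH^n\subset\R^{n+1}$ for the form $-x_0^2+x_1^2+\dots+x_n^2$, with standard basis $e_0,\dots,e_n$. Let $G$ be the group of integral matrices that act as orientation preserving isometries of $\HH^n$. It is a lattice, and its parabolic fixed points correspond to the primitive future-pointing null vectors $\xi\in\Z^{n+1}$. The horoballs
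\[
B_\xi=\{x\in\HH^n:-\langle x,\xi\rangle\le\tfrac12\}
\]
are pairwise disjoint, because $1\le-\langle\xi,\xi'\rangle\le2\langle x,\xi\rangle\langle x,\xi'\rangle$ for $\xi\ne\xi'$ and $x\in\HH^n$.

Let $p\ge5$ be a prime and let $G(p)$ be the principal congruence subgroup, which is torsion free. Remove the interiors of the horoballs from $\HH^n$, and let $Q$ be the quotient by $G(p)$. The stabilizer of $\xi$ in $G(p)$ acts on the positive definite lattice $(\xi^\perp\cap\Z^{n+1})/\Z\xi$ trivially modulo $p$, and hence trivially. So it acts on $\partial B_\xi$ by translations, and the boundary components of $Q$ are tori. Up to conjugacy, $G$ contains only finitely many nontrivial elements that translate some $\partial B_\xi$ by less than $\ell_0$. We fix $p$ so large that $G(p)$ contains none of them.

For a unit vector $v\in\Z^{n+1}$, the infimum of $-\langle\cdot,\xi\rangle$ on the hyperplane $\HH^n\cap v^\perp$ is $|\langle v,\xi\rangle|$. So this hyperplane meets $B_\xi$ exactly when $v\perp\xi$. In that case it meets $\partial B_\xi$ in a Euclidean hyperplane whose unit normal is the class of $v$ in the Euclidean space $\xi^\perp/\R\xi$. We note that
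\begin{equation}\label{eq:parallel}
\text{unit vectors $v,v'\in\xi^\perp\cap\Z^{n+1}$ with $v\equiv v'\bmod p$ have the same class.}
\end{equation}
Indeed, $|\langle v,v'\rangle|\le1$ and $\langle v,v'\rangle\equiv1\bmod p$, so $\langle v,v'\rangle=1$.

Let $\Sigma$ and $\Sigma'$ be the images in $Q$ of the hyperplanes orthogonal to the unit vectors $e_n$ and $w=2e_0+e_1+2e_n$. Two vectors in the orbit $G(p)e_n$ have product $\equiv1\bmod p$. They are therefore not opposite, and if they are distinct, their hyperplanes are disjoint. The same holds for $G(p)w$. Both families of hyperplanes are locally finite, so $\Sigma$ and $\Sigma'$ are embedded and co-oriented. A vector of $G(p)e_n$ and one of $G(p)w$ have product $\equiv2\bmod p$, which has absolute value at least $2$. Their hyperplanes are thus disjoint and do not meet a common horoball.

By \eqref{eq:parallel}, $\Sigma$ meets each boundary torus in parallel flat subtori with the same co-orientation. If there is at least one, then $\varphi$ is nonzero on that torus. The same applies to $\Sigma'$, which meets the boundary because $w\perp e_0+e_n$. This proves (1).

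Let $\Pi$ be the hyperbolic plane orthogonal to $e_3,\dots,e_n$, with a fixed orientation. The subgroup of $G(p)$ that fixes these vectors acts on $\Pi$ as a noncocompact lattice. Let $S$ be the quotient of the part of $\Pi$ outside the open horoballs. It is a compact oriented surface with nonempty boundary, and it maps to $\Sigma$. Fix $\xi$. Each curve of $\partial S$ in the corresponding torus lifts to a straight line $\gamma\Pi\cap\partial B_\xi$ with $\gamma\in G(p)$. This line has the normal frame $(\gamma e_3,\dots,\gamma e_n)$, whose class in $\xi^\perp/\R\xi$ does not depend on $\gamma$ by \eqref{eq:parallel}. Since $\gamma$ preserves the orientation of $\HH^n$, the frame determines both the direction of the line and its boundary orientation. So all these curves are positive multiples of one slope. They lie in $\Sigma$, so $\varphi$ vanishes on them.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:lower} and Corollary~\ref{cor:order}}

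\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Fix the data of Lemma~\ref{lem:arith} and a boundary torus $T_1$ that meets the image of $S$. Put $a=a_{T_1}$ and extend $a$ to a basis of $H_1(T_1;\Z)$. Some other vector $b$ of this basis has $\varphi(b)\neq0$. Choose slopes as follows, with only the first depending on $q$:
\begin{itemize}
\item on $T_1$, the slope $a+qb$;
\item on every other torus $T$ that meets the image of $S$, the slope $a_T$;
\item on the remaining tori that meet $\Sigma$, a slope in the kernel of $\varphi$;
\item on the tori that do not meet $\Sigma$, a slope in the kernel of $\psi$.
\end{itemize}
All slopes have length in $[\ell_0,Cq]$. Give the filling $M_1$ the metric of Lemma~\ref{lem:fill}. Then $\vol(M_1)\le C$ and $\sys(M_1)\ge q^{-C}$. All sectional curvatures are negative at some point, so $M_1$ has rank one and its universal cover is irreducible. In particular, $M_1$ is admissible.

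The class $\psi$ vanishes on all slopes. After division by a suitable integer it defines a surjection $\pi_1(M_1)\to\Z$. Let $M$ be the associated cyclic cover of degree $j$. It is admissible, with $\vol(M)\le Cj$ and $\sys(M)\ge q^{-C}$. It is the filling of the corresponding cover $\hat Q$ of $Q$ along the lifted slopes.

Let $U$ be the union of $\Sigma$ and the boundary tori that meet $\Sigma$. It is disjoint from $\Sigma'$, so its preimage in $\hat Q$ consists of $j$ disjoint copies $U_1,\dots,U_j$. Let $a_i,b_i$ be the copies of $a,b$ in $U_i$, and let $\varphi_i$ be the class dual to the copy of $\Sigma$ in $U_i$.

The surface $S$ lifts to $U_i$. Its boundary curves outside the copy of $T_1$ are multiples of filling slopes. Hence $la_i=0$ in $H_1(M;\Z)$ for some integer $l>0$. Since also $a_i+qb_i=0$, each $b_i$ is a torsion element of $H_1(M;\Z)$.

The class $\varphi_i$ vanishes on the boundary tori outside $U_i$. On the slopes in $U_i$ it takes only the values $0$ and $q\varphi(b)$. Therefore $(\varphi_1,\dots,\varphi_j)$ induces a homomorphism $H_1(M;\Z)\to(\Z/q\Z)^j$, which sends $b_i$ to $\varphi(b)$ times the $i$-th standard generator. It follows that
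\[
|\tors H_1(M;\Z)|\ge\bigl(q/|\varphi(b)|\bigr)^j .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:order}]
The upper bound is Theorem~\ref{thm:upper}, summed over $k$. For the lower bound, let $C_0$ be the constant of Theorem~\ref{thm:lower}, and apply that theorem with $j=\lfloor v/C_0\rfloor$ and $q=\lfloor s^{-1/C_0}\rfloor$.
\end{proof}

\end{document}
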